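\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}

\title{Four-coloring planar graphs in polylogarithmic time and linear work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Planar graphs can be $4$-colored in linear time, by a recent theorem of Inoue,
Kawarabayashi, Miyashita, Mohar, Thomassen and Thorup, and triangle-free planar
graphs can be $3$-colored in linear time, by a theorem of Dvo\v{r}\'ak,
Kawarabayashi and Thomas. Both algorithms are sequential. The fast parallel
algorithms for coloring planar graphs, which date from the 1980s, use five colors.

We give a deterministic parallel algorithm that $4$-colors a plane graph in
polylogarithmic time with linear total work. In particular, four-coloring planar
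graphs is in NC. The same method $3$-colors a triangle-free plane graph in time
$O(\log^2 n\log^* n)$, again with linear work.
\end{abstract}

\section{Introduction}

We are concerned with two classical results, the Four-Color
Theorem~\cite{AppHak,RSST} and Gr\"otzsch's theorem~\cite{Gro}.

\begin{theorem}\label{classical}
A planar graph has chromatic number at most four, and at most three if it has no
triangle.
\end{theorem}

The sequential complexity of finding these colorings is now settled. For
triangle-free graphs, Dvo\v{r}\'ak, Kawarabayashi and Thomas~\cite{DKT} reduced
the $O(n\log n)$ bound of Kowalik~\cite{Kow} to $O(n)$. For four colors the
quadratic bound of~\cite{RSST} stood for thirty years, until Inoue, Kawarabayashi,
Miyashita, Mohar, Thomassen and Thorup obtained $O(n\log n)$ in~\cite{Near} and
$O(n)$ in~\cite{Lin}.

Much less is known in parallel. Planar graphs can be $5$-colored in
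polylogarithmic time~\cite{BoyKar,GPS,Naor}, even with linear work~\cite{HCD}. As
far as we know, no polylogarithmic-time algorithm with polynomially many
processors has been given for either part of Theorem~\ref{classical}. The question
of parallelism is raised in~\cite{Near}, where a lower bound for distributed
algorithms is taken as a sign that little can be gained. We show that with shared
memory both problems can be solved in polylogarithmic time, at no asymptotic cost
in work. Our model is the CRCW PRAM with words of $\Theta(\log n)$ bits.

\begin{theorem}\label{main4}
A plane graph on $n$ vertices can be $4$-colored deterministically in time
$(\log n)^{O(1)}$ with $O(n)$ work. It can also be $4$-colored deterministically
in time $O(\log^4 n)$ with $O(n\log^2 n)$ work.
\end{theorem}

\begin{theorem}\label{main3}
A triangle-free plane graph on $n$ vertices can be $3$-colored deterministically
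in time $O(\log^2 n\log^* n)$ with $O(n)$ work.
\end{theorem}

\noindent
The work bounds assume that a drawing is part of the input. One can be computed in
time $O(\log n)$ by $O(n)$ processors~\cite{RamRei}, so both search problems are
in NC for abstract planar graphs. On a single processor our algorithms take linear
time, and thus the two theorems contain the time bounds of~\cite{Lin}
and~\cite{DKT}.

The algorithm simplifies the graph in linearly many places at once, colors the
smaller graph recursively, and then undoes the simplifications. For four colors we
rely on the computer-assisted theorem of~\cite{Near}, by which a triangulation has
linearly many D-reducible configurations or linearly many short separating cycles.
From that paper we also take the idea of serving a constant fraction of the
configurations with a single Kempe change. A random Kempe change is easy to perform
in parallel, but three difficulties remain.

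First, the classical treatment of a separating cycle colors one side and uses the
outcome to decide how to modify the other side. We use local replacements instead,
which are fixed before anything is colored. Second, the derandomization
in~\cite{Near} decides about the Kempe chains one at a time. We sort the chains
into a bounded number of classes and try every union of classes. Third, linear work
leaves only $O(n/\log n)$ operations for each Kempe change. As in~\cite{Lin}, we
tabulate pieces of logarithmic size. Above that scale we evaluate one Boolean
circuit on $\Theta(\log n)$ parts of the graph simultaneously, and we construct the
necessary partitions in parallel.

For three colors no Kempe changes are needed, but the supply of reductions has to
be established. The configurations used in~\cite{DKT} each contain a vertex of
degree at most three, so a square grid has only $O(\sqrt n)$ of them. We prove that
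linearly many local reductions always exist (Theorem~\ref{many}). In the
triangle-free case the proof does not depend on a computer. All our constants are
very large, and one of them comes from a finiteness argument; the algorithms are
not meant to be practical.

We mention some further related work. He~\cite{He} four-colored perfect planar
graphs in NC, and Khuller~\cite{Khu} five-colored graphs with no $K_5$ minor in NC.
Deterministic $(\Delta+1)$-coloring in polylogarithmic time and linear work was
achieved recently~\cite{GhaJia,HutMel}. In the distributed LOCAL model both of our
problems require $\Omega(n)$ rounds~\cite{ABBE,CheMuk}. Replacing a piece with a
small boundary by a smaller equivalent piece is a known technique~\cite{ACPS,Meta},
which Bodlaender and Hagerup~\cite{BodHag} used in parallel for graphs of bounded
tree-width.

{\em Graphs} are simple, while {\em multigraphs} may have parallel edges but no
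loops. Drawings are in the sphere. A {\em triangulation} is a connected plane graph
in which every face is bounded by a triangle, and a {\em multi-triangulation} is a
multigraph with the same property. For a set $Z$ of vertices, $N(Z)$ is the set of
vertices outside $Z$ with a neighbor in $Z$, and the {\em volume} of $Z$ is the sum
of the degrees of its members. Two vertex sets {\em touch} if they intersect or are
joined by an edge. Two cycles {\em cross} if one has edges strictly on both sides of
the other.

\section{Reductions}\label{sec:red}

We treat both problems together. Fix $k\in\{3,4\}$. An {\em instance} is a
triangulation $G$ whose edges are declared {\em real} or {\em auxiliary}, so that
all edges are real if $k=4$, and no triangle consists of real edges if $k=3$. A
{\em coloring} of $S\subseteq V(G)$ is a map $S\to\{1,\ldots,k\}$ under which every
real edge of $G[S]$ has ends of different colors.

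A {\em patch} is a non-empty set $Z\subsetneq V(G)$ such that $G[Z]$ is connected.
Let $U(Z)$ be the union of $Z$ with the open edges and faces incident with $Z$.
This set is open and connected and its frontier lies in $G[N(Z)]$, so it is a face
of $G[N(Z)]$. If $U(Z)$ is an open disk, then the closed walk along its boundary is
the {\em ring} of $Z$. A ring may repeat vertices.

We recall D-reducibility, following~\cite{Near}; here $k=4$. A {\em split} is one
of the three partitions $\pi$ of the colors into two pairs. In a properly colored
graph, a {\em $\pi$-chain} is a component of the subgraph induced by the two colors
of a pair of $\pi$. A {\em Kempe change} selects a split $\pi$ and any set of
$\pi$-chains, and swaps the two colors on each selected chain.

Let $Y$ be a patch with a ring. A {\em ring coloring} assigns colors to the
positions of the ring, with different colors at consecutive positions. It is {\em
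$0$-extendible} if it extends properly to $Y$. A ring coloring $\psi$ is {\em
$(i+1)$-extendible} if it is $i$-extendible or has the following property: whenever
$\psi$ is the sequence of colors along a facial walk of a properly $4$-colored plane
graph, some Kempe change in that graph makes the sequence $i$-extendible. The {\em
level} of $\psi$ is the least $i$ for which it is $i$-extendible, or $\infty$ if
there is none. The patch is {\em D-reducible} if all its ring colorings have finite
level.

A cycle is {\em obstructing} if it has length at most four and a vertex on each
side, or length five and at least two vertices on each side. We need only the
following weak form of the main result of~\cite{Near}; see also~\cite[Theorem~3]{Lin}.

\begin{theorem}[\cite{Near}]\label{inoue}
There are constants $K_0$ and $c_0>0$ such that every triangulation on $n>K_0$
vertices has at least $c_0n$ pairwise non-touching D-reducible patches of volume at
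most $K_0$, or at least $c_0n$ pairwise non-crossing obstructing cycles.
\end{theorem}

The next lemma is essentially due to Birkhoff~\cite{Bir}. We include a proof because
the precise dichotomy matters to us.

\begin{lemma}\label{birkhoff}
Let $k=4$, and let $Z$ be a patch whose ring is a cycle of length at most five. Then
either $Z$ is D-reducible, or the ring has length five and every ring coloring that
uses only three colors is $0$-extendible.
\end{lemma}

\begin{proof}
Let the ring be $v_0v_1\cdots v_{\ell-1}$. We regard ring colorings up to permutation
of the colors. Let $S$ consist of those of level zero and $T$ of those of infinite
level, and assume that $T\ne\emptyset$. Let $P$ be the plane graph formed by the ring,
$Z$ and the edges incident with $Z$. On the other side of the ring we may identify two
non-consecutive vertices, or add non-crossing chords, or add a vertex adjacent to the
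whole ring. Each time the result is planar and loopless, so the Four-Color Theorem
provides a member of $S$ that obeys the added constraint. In particular
$S\ne\emptyset$, and hence $\ell\ne3$.

Let $\ell=4$. A ring coloring is determined by two bits, which tell whether $v_0,v_2$
have equal colors and whether $v_1,v_3$ do. Take a split with the colors of $v_0,v_2$
in one pair and those of $v_1,v_3$ in the other. By planarity, $v_0,v_2$ lie in
different chains or $v_1,v_3$ do. Thus some Kempe change alters exactly one bit. It
follows that $T$ contains two colorings that differ in exactly one bit. But $S$ has a
member with any prescribed value of the other bit, a contradiction.

Let $\ell=5$, and read indices modulo five. Let $a_i$ be the coloring with three
colors in which the color of $v_i$ appears only once. Let $b_i$ be the coloring with
four colors in which $v_{i-1}$ and $v_{i+1}$ agree. These are all the ring colorings.
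By the first paragraph, $S$ meets each of the sets
\[
E_i=\{b_i,a_{i-2},a_{i+2}\},\quad F_i=\{a_i,b_i,b_{i-2},b_{i+2}\},\quad
A=\{a_0,\ldots,a_4\}.
\]
Consider $a_0=(3,1,2,1,2)$ or $b_2=(3,1,4,1,2)$ with the split $\{1,3\},\{2,4\}$. By
planarity some Kempe change alters only $v_3$ or only $v_2$ on the ring. By symmetry
we obtain, for all $i$ and $s\in\{1,-1\}$,
\[
a_i\in T\Rightarrow T\cap\{a_{i+s},b_{i+2s}\}\ne\emptyset,\qquad
b_i\in T\Rightarrow T\cap\{b_{i+2s},a_{i-2s}\}\ne\emptyset .
\]
Suppose that $T$ meets $A$. Since $S$ meets $A$ too, we may assume that $a_0\in T$ and
$a_1\notin T$. Then $b_2\in T$, and since $S$ meets $E_2$ we have $a_4\notin T$. The two
implications with $s=-1$ now give $b_3,b_0\in T$. Thus $F_0\subseteq T$, a
contradiction. Hence $T\cap A=\emptyset$, and the second implication shows that $T$
contains every $b_i$. Since $S$ meets every $F_i$, we conclude that $A\subseteq S$.
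\end{proof}

Now let $k$ be three or four. A {\em reduction} at a patch $Z$ erases $Z$ and the
edges incident with it, and draws in $U(Z)$ a set $Z'$ of fewer than $|Z|$ new
vertices, together with new edges that each have an end in $Z'$. The result must be a
multi-triangulation, with all edges real if $k=4$ and with no real triangle if $k=3$.

Consider the colorings of $N(Z)$ that extend to $Z'$ after the reduction. The
reduction is {\em exact} if all of them extend to $Z$ in $G$. When $k=4$, we say that
it has {\em hole} $Y$ if $Y\subseteq Z$ is a D-reducible patch and all of them extend
to $Z\setminus Y$ in $G$. A reduction is {\em sound} if it is exact or has a hole.

For example, if $Z$ has a ring and $|Z|\ge2$, then we can replace $Z$ by a single vertex
joined to every position of the ring. We call this the {\em cone} reduction. We shall
also contract edges. When we do, each of the two faces at the contracted edge collapses
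to one edge, which is real if one of the two merged edges was real.

\begin{lemma}\label{bulky}
There is a constant $\beta$ such that every patch $Z$ with $|N(Z)|\le10$ and
$|Z|>\beta$ has an exact reduction.
\end{lemma}

\begin{proof}
Let the {\em type} of a patch $Z$ with $|N(Z)|\le10$ consist of the plane graph
$G[N(Z)]$, its set of real edges, its face $U(Z)$, and the set of colorings of $N(Z)$
that extend to $Z$. Up to homeomorphism there are finitely many types. For each type
that occurs in some instance, fix an example $Z'$ of minimum size, and let $\beta$ be
the largest of these sizes. If $|Z|>\beta$, then we copy the example of the same type
into $U(Z)$. A real triangle through a new vertex would lie in $Z'\cup N(Z)$, and so
would be present in the example. Thus this is a reduction, and it is exact.
\end{proof}

We call a patch as in Lemma~\ref{bulky} {\em bulky}. Next we show that reductions do not
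interfere with each other.

\begin{lemma}\label{simul}
Let sound reductions be given at pairwise non-touching patches $Z_1,\ldots,Z_r$ of an
instance $G$. By a change inside each $U(Z_i)$ that depends only on the $i$-th reduction,
$G$ can be turned into an instance $G'$ with at most $|V(G)|-r$ vertices. For every
coloring of $G'$, its restriction to $V(G)\setminus\bigcup Z_i$ extends, separately at
each $Z_i$, to a coloring of all vertices of $G$ outside the holes.
\end{lemma}

\begin{proof}
The sets $U(Z_i)$ are disjoint and no $N(Z_i)$ meets any $Z_j$, so we can perform all the
reductions. No edge joins two different sets $Z_i'$, and no new edge joins two old
vertices. Hence every triangle of the resulting multi-triangulation is already present
after just one of the reductions, and is not real if $k=3$.

Parallel edges have an end in some $Z_i'$ and lie in $U(Z_i)$. From each class of parallel
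edges keep one, real if possible, and treat the others one at a time. Let $e$ be such an
edge, let $e_0$ be the kept edge of its class, and let $a,b$ be the third vertices of the
two faces at $e$. The closed curve $e\cup e_0$ separates $a$ from $b$, so they are distinct
and non-adjacent. Replace $e$ by the edge $ab$, which we declare real if $k=4$ and
auxiliary if $k=3$. This alters only faces in $U(Z_i)$, so the replacements for different
$i$ commute. In the end we have an instance $G'$. Vertices that were joined by a real edge
before the replacements still are, and so the last assertion follows from soundness.
\end{proof}

\section{Graph representation}\label{sec:repr}

In our model an arbitrary processor succeeds when several write to the same cell.
Arithmetic, shifts and bitwise operations on words take unit time, and {\em work} is the
total number of operations; see~\cite{JaJa}. Until the end of Section~\ref{sec:alg}, $n$ is
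the number of vertices of the input graph, which we assume to be large, and $L$ is the
largest power of two not exceeding $\log_2 n$. Every graph that we handle has size $O(n)$.

The input lists the edges at each vertex in cyclic order, and we regard different
components as drawn in different spheres. In a triangulation, each face points to its edges
and vertices, each edge to its two faces, and each vertex to one incident edge. Changes of
bounded size in disjoint regions can then be made simultaneously in constant time. We use
the following tools on inputs of size $m$.

\begin{itemize}
\item Prefix sums, list ranking, compaction, and sorting by keys of value $O(L)$ take time
$O(L)$ and work $O(m+L)$~\cite{JaJa}.
\item A graph of bounded degree can be properly colored with $O(1)$ colors within the same
bounds. (A bounded number of rounds of deterministic coin tossing~\cite{GPS} leave $O(L)$
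colors; then the color classes are recolored greedily in turn.)
\item A planar graph can be oriented with out-degrees at most six in time $O(L\log^*n)$ and
work $O(m)$~\cite{ChrEpp}. After that, adjacency can be tested in constant time.
\item Connected components can be found in time $O(\log m)$ by $O(m)$ processors with $O(m)$
memory cells~\cite{ShiVis}.
\end{itemize}

The following lemma is a simple case of a method of Luby~\cite{Luby}.

\begin{lemma}\label{cut}
Suppose we are given $m$ pairs $(x,y)$ of distinct $O(L)$-bit integers, with non-negative
$O(L)$-bit weights. In time $O(L^2)$ and work $O(m+L^2)$ we can find a function $\chi$ with
values in $\{0,1\}$, computable in constant time, such that the pairs with
$\chi(x)\ne\chi(y)$ carry at least half of the weight.
\end{lemma}

\begin{proof}
We take $\chi(x)=\sum_j s_jx_j \bmod 2$, where $x_j$ is the $j$-th bit of $x$. Sort the pairs
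by the highest bit in which they differ. Whether $\chi$ separates a pair of class $j$ depends
only on $s_0,\ldots,s_j$, and the answer changes with $s_j$. So we choose $s_0,s_1,\ldots$ in
order, each time separating at least half of the weight of the corresponding class. Each
choice needs one summation over that class. Parities and highest bits of words are read from
tables of size $O(\sqrt n)$, prepared once.
\end{proof}

We also need to cut a planar graph into small pieces with linear work. The inner loop below
combines the star contractions of~\cite{CHW} with separators, in the manner of Levi and
Ron~\cite{LevRon}. We use the following theorem of Lipton and Tarjan~\cite{LipTar}.

\begin{theorem}\label{separator}
In a planar graph on $h$ vertices one can find, for any $r\ge1$ and in sequential time
$O(h\log h)$, a set of $O(h/\sqrt r)$ vertices whose deletion leaves components with at most
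$r$ vertices each.
\end{theorem}

\begin{lemma}\label{partition}
There is a constant $a\ge1$ with the following property. Given a cubic planar graph with $m$
edges and a number $\lambda$ with $2\le\lambda\le L^2$, we can partition its vertices into
parts of size at most $\lambda^a$ so that at most $m/\lambda$ edges join different parts. This
takes time $L^{O(1)}$ and work $O(m)+L^{O(1)}$.
\end{lemma}

\begin{proof}
Call an edge {\em cut} if it joins different parts. We begin with a slower procedure.

\begin{itemize}
\item[(1)] {\em Let $J$ be a planar multigraph with $m'$ edges, no isolated vertex and maximum
degree at most $d\le L^{O(1)}$. In time $L^{O(1)}$ and work $O(m'\log^2(d\lambda))+L^{O(1)}$ we
can partition $J$ into connected parts of size at most $r=C(d\lambda)^2$ with at most
$m'/\lambda$ cut edges, where $C$ is an absolute constant.}
\end{itemize}

\noindent
Start with singletons and repeat the following, with one processor for each part. Let $W$ be
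the current number of cut edges. Each part $P$ incident with a cut edge selects another part
$P^*$ to which it has the most edges, say $w(P)$. Contracting the parts and suppressing
parallel edges gives a planar, and hence $5$-degenerate, graph. Therefore $\sum w(P)\ge W/5$.
Lemma~\ref{cut} yields $\chi$ and $i\in\{0,1\}$ such that the parts with
$\chi(P)=i\ne\chi(P^*)$ have total weight at least $W/20$. Merge each of them into its $P^*$.
The merged sets have at most $r+dr^2$ vertices, and at most $19W/20$ cut edges remain.

To each set with more than $r$ vertices apply Theorem~\ref{separator}, and make the deleted
vertices and the remaining components into parts. This cuts $O(dm'/\sqrt r)$ edges in total,
which is at most $m'/(40\lambda)$ if $C$ is large. After $j$ repetitions we have
$W\le(19/20)^jm'+m'/(2\lambda)$, so $O(\log\lambda)$ repetitions suffice. Each takes work
$O(m'\log(d\lambda))+L^{O(1)}$. This proves (1).
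\medskip

Choose $a\ge3$ with $2^{0.7a-2}\ge9C$. We construct the required partition with connected
parts. If $\lambda<2^{10}$, then we use (1) with $d=3$. Otherwise we first construct the
partition for $\kappa=\lambda^{1/10}$ and contract its parts, discarding loops and setting
isolated vertices aside. The resulting multigraph has at most $m/\kappa$ edges and maximum
degree at most $3\kappa^a$, and we apply (1) to it. Each part obtained represents at most
$\kappa^aC(3\kappa^a\lambda)^2=9C\lambda^{2+0.3a}\le\lambda^a$ original vertices.

Each contracted multigraph is computed from the preceding one, and the contractions are undone
only once, at the end. Thus, apart from the terms $L^{O(1)}$, the stage with parameter $\lambda$
takes work $O(m\lambda^{-1/10}\log^2\lambda)$. These quantities sum to $O(m)$ over all stages.
\end{proof}

\section{Packed colorings}\label{sec:packed}

In this section $k=4$, and $K$ is a constant. Let $G$ be a disjoint union of triangulations,
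each with at least four vertices, and let $m=|V(G)|$. We are given pairwise non-touching
D-reducible patches of volume at most $K$, called holes, and a coloring of all other vertices. A
hole is {\em open} until it has been colored. Chains always refer to the subgraph induced by the
colored vertices. We need three operations.

\begin{description}
\item[Inspect.] Given a split $\pi$, report for each open hole $Y$ and each $v\in N(Y)$ the color
of $v$ and a {\em name} of the $\pi$-chain containing $v$. Names are $O(L)$-bit integers, and two
names are equal exactly when the chains are.
\item[Swap.] Following Inspect, we receive a bit for each reported pair $(Y,v)$, depending only on
the reported name. Swap the colors on the reported chains whose bit is one.
\item[Fill.] Record given colorings of some of the open holes.
\end{description}

\begin{lemma}\label{packed}
After preprocessing with work $O(m)+L^{O(1)}$, each operation can be performed with work
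$O(h+m/L)+L^{O(1)}$, where $h$ is the number of open holes. The whole coloring can be read out
with work $O(m)+L^{O(1)}$. Each of these tasks takes time $L^{O(1)}$. They use tables that depend
only on $n$ and are built once, in time $L^{O(1)}$ and work $o(n)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the cubic planar graph whose {\em nodes} are the pairs $(v,e)$, where $e$ is an
edge of $G$ at $v$. We join $(v,e)$ to $(v,e')$ if $e,e'$ are consecutive around $v$, and we join
$(u,uv)$ to $(v,uv)$. There are at most $6m$ nodes. The node $(v,e)$ carries the color of $v$, or
a blank. For a split $\pi$, an edge of $\Gamma$ is {\em active} if its ends have colors, possibly
equal, from the same pair of $\pi$. The $\pi$-chains correspond to the components formed by the
colored nodes and the active edges. Below, ``component'' always refers to active edges.

\medskip\noindent{\em Blocks and cells.}
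Apply Lemma~\ref{partition} to $\Gamma$ with the parameter $L^2$, obtaining the {\em coarse} parts,
and again with the parameter $\lambda=L^{1/(2a)}$. The {\em fine} parts are those of the common
refinement; each has at most $\sqrt L$ nodes. A {\em port} is a node with a neighbor in another
fine part. There are $O(m/\lambda)$ ports.

Give each port weight $\lambda$ and every other node weight one. The total weight is $O(m)$, and a
coarse part has weight at most $R=\lambda L^{2a}$. By prefix sums we group the coarse parts into
$O(1+m/R)$ {\em blocks} of weight at most $2R$. A block has at most $p=\lceil2L^{2a}\rceil$ ports.
An {\em exit} is a node with a neighbor in another block. Every exit is a port, and there are
$O(m/L^2)$ exits.

Blocks have size $L^{O(1)}$, so each can be served by a single processor. That processor groups the
fine parts of its block into {\em cells} with at most $\varepsilon L$ nodes, all but one of which
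have at least $\varepsilon L/2$ nodes. Here $\varepsilon>0$ is a small constant. There are
$O(1+m/L)$ cells. The ports of a block are numbered consecutively, cell by cell.

\medskip\noindent{\em Components in a cell.}
A plane graph with $s$ vertices can be encoded in $O(s)$ bits in linear time~\cite{Tur}. We number
the nodes of a cell in the order given by such a code of the subgraph that they induce. One word
stores this code, the set of ports and all the colors. For small $\varepsilon$, this word together
with a split and a subset of the cell occupies at most $L/2$ bits. So we can tabulate any
polynomial-time function of these data.

The {\em cell leader} of a node is the first port of its component within the cell, or the first
node if that component has no port. The tables give the cell leader of a specified node. They give
a packed list of the colors and cell leaders of all ports of the cell, with $O(\log L)$ bits for
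each port. They also give the word obtained by swapping colors on the components that meet a
specified set of nodes or ports.

\medskip\noindent{\em Components in a block.}
The {\em port graph} of a block joins each of its ports to its cell leader, and also contains the
active edges between ports of the block. Two ports are connected in the port graph exactly when an
active path joins them within the block. The port graph is described by a string of $O(p\log L)$
bits. This string has a fixed portion, which lists the edges of $\Gamma$ between ports, the first
port number of the cell of each port, and the exits. Its other portion is the concatenation of the
packed lists of the cells. Assembling the strings of all blocks takes constant work for each cell
and each word, and thus $O(m/L)+L^{O(1)}$ in total.

We need two computations on each port graph. The first finds the {\em block leader} of every port,
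that is, the first exit of its component, or the first port if there is no exit. The second
receives a set of marked ports and finds all ports whose component contains a mark. Each is
performed by a Boolean circuit of size $p(\log p)^{O(1)}$. Indeed, each has an algorithm with $O(p)$
processors and memory cells and time $(\log p)^{O(1)}$, based on~\cite{ShiVis}, and the memory
accesses of one step can be simulated in the usual way by sorting networks~\cite{Bat}. After padding
the inputs, the same two circuits serve all blocks.

We evaluate a circuit on $L$ blocks at a time. Each wire is represented by a word whose $i$-th bit
belongs to the $i$-th block, so that each gate costs one bitwise operation. To convert the inputs to
this form and the outputs back, we transpose $L\times L$ bit matrices. One transposition takes
$O(L\log L)$ shifts and masks, by recursively exchanging off-diagonal quadrants. Thus a group of $L$
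blocks costs $p(\log L)^{O(1)}$ operations. There are $O(1+m/(RL))$ groups, and so the total is
\[
\frac{m(\log L)^{O(1)}}{\lambda L}+L^{O(1)}=O(m/L)+L^{O(1)},
\]
because $\lambda$ is a fixed positive power of $L$. The outputs remain packed, and any one entry can
be read in constant time.

\medskip\noindent{\em The operations.}
The {\em exit graph} joins each exit to its block leader, and also contains the active edges between
different blocks. It has size $O(m/L^2)$, so with work $O(m/L)$ we find its components and label each
by one of its exits. To name the chain of a node, pass to its cell leader. If that is a port, pass to
its block leader, and if that is an exit, pass to its label. The name is the number of the node
reached. This node belongs to the component of $\Gamma$ in which we started, and it is the same for
all starting nodes of that component.

Each block keeps a list of its nodes $(v,e)$ such that $e$ is incident with an open hole. These lists
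have total length at most $2Kh$. Inspect performs the computations above and then finds the color and
name of each listed node in constant time.

For Swap, each listed node that receives the bit one marks the node that names its chain. Every exit
whose label is marked becomes marked as well. The second circuit spreads the marks on ports within
each block. Now the components of cells that contain a mark are exactly those that belong to a
selected chain, and a bounded number of table look-ups for each cell swap their colors.

For Fill, all nodes of the vertices of an open hole are listed. So each block scans its list, writes
the new colors, and drops the entries that are no longer needed. All the bounds follow.
\end{proof}

\begin{lemma}\label{extend}
Given $G$, the holes and a coloring of the other vertices, we can find a coloring of $G$ in time
$L^{O(1)}$ and work $O(m)+L^{O(1)}$. We can also do so in time $O(L^3)$ and work $O(mL^2)+L^{O(1)}$.
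\end{lemma}

\begin{proof}
Since the holes do not touch, the ring of an open hole is a facial walk of the colored subgraph. By
the level of the hole we mean the level of its current ring coloring. There are finitely many possible
holes, so levels are bounded by a constant $t$ and can be read from a fixed table. We claim that the
following holds for some constant $\rho>0$.

\begin{itemize}
\item[(1)] {\em Given a set $\mathcal A$ of open holes of positive level, we can perform a Kempe change
that lowers the levels of at least $\rho|\mathcal A|$ of them, using $O(1)$ operations Inspect and Swap,
additional time $O(L^2)$ and additional work $O(h+L^2)$.}
\end{itemize}

\noindent
Inspect all three splits. At most $K$ chains of a split meet a given ring, so in constant time each hole
can find out which Kempe changes lower its level. By the definition of level, at least one does. Fix a
split that succeeds for a set $\mathcal A'$ of at least $|\mathcal A|/3$ holes, and inspect it again.

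For every hole of $\mathcal A'$, list the pairs of distinct names on its ring. There are at most
$K^2|\mathcal A'|$ pairs, counted with multiplicity. Let $j=\lceil\log_2(2K^2)\rceil$, and apply
Lemma~\ref{cut} $j$ times, each time to the pairs not yet separated. This assigns to every name a class
in $\{0,1\}^j$ so that at most $|\mathcal A'|/2$ of the pairs lie within a class. For at least half of
the holes of $\mathcal A'$, therefore, the chains meeting the ring have distinct classes. Each such hole
selects a set $\Lambda\subseteq\{0,1\}^j$ such that swapping the reported chains with class in $\Lambda$
lowers its level. We perform Swap for the set selected most often. This proves (1) with
$\rho=2^{-2^j}/6$.
\medskip

We now proceed in phases, as in~\cite{Near}. A phase starts with $\mathcal A$ equal to the set of all
open holes. While $\mathcal A\ne\emptyset$, we fill its members of level zero and remove them from
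$\mathcal A$, apply (1) to the rest, and retain only those whose level went down. The phase ends after
at most $t+1$ iterations, having filled at least a fraction $\rho^t$ of the open holes. Hence there are
$O(L)$ phases, and the values of $h$ sum to $O(m)$ over all of them. Lemma~\ref{packed} gives the first
pair of bounds. For the second, we store the coloring in an ordinary array and find the chains directly
by~\cite{ShiVis}, in time $O(L)$ and work $O(mL)$ for each operation.
\end{proof}

\section{The algorithm}\label{sec:alg}

The progress of the algorithm is guaranteed by the following theorem, which is proved in
Section~\ref{sec:correct}.

\begin{theorem}\label{many}
There are constants $K\ge3$ and $c>0$ such that, for $k\in\{3,4\}$, every instance $G$ with more than $K$
vertices has at least $c|V(G)|$ patches of volume at most $K$ that admit a sound reduction.
\end{theorem}

Granting this, we obtain Theorems~\ref{main4} and~\ref{main3} from one algorithm.

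\begin{algorithm}\label{alg}
A deterministic parallel algorithm achieves the following.\\
{\em Input:} A number $k\in\{3,4\}$ and a plane graph on $n$ vertices, which is triangle-free if $k=3$.\\
{\em Output:} A proper $k$-coloring of the graph.\\
{\em Time:} $O(\log^2n\log^*n)$ if $k=3$, and $(\log n)^{O(1)}$ if $k=4$.\\
{\em Work:} $O(n)$.
\end{algorithm}

\begin{proof}[Description]
Components with at most two vertices are colored at once. For every facial walk $v_1\cdots v_\ell$ of
another component, we draw in the face a new cycle $u_1\cdots u_\ell$, the edges $u_iv_i$ and $u_iv_{i+1}$
(indices modulo $\ell$), and a new vertex adjacent to all $u_i$. The new edges are real if $k=4$ and
auxiliary if $k=3$. Using list ranking, this takes time $O(L)$ and work $O(n)$. It produces a disjoint
union of instances with $O(n)$ vertices in total.

We color such a union $G$, with $m$ vertices, recursively. Components with at most $K$ vertices are
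detected by bounded searches, colored by exhaustive search, and removed; the colorings exist by
Theorem~\ref{classical}. If anything remains, we prepare for adjacency tests and list all patches of volume
at most $K$. Every vertex of such a patch has degree at most $K$, so a vertex lies in boundedly many of them
and can find them in constant time.

Whether a patch $Z$ admits a sound reduction depends only on the faces incident with $Z$ and on the real
edges of $G[Z\cup N(Z)]$. For volume at most $K$ there are finitely many possibilities, so a fixed table
supplies a sound reduction whenever one exists. Each patch for which this succeeds touches boundedly many
others. We color the graph of this touching relation with $O(1)$ colors and take a largest color class. By
Theorem~\ref{many}, its size is at least a constant fraction of the number of remaining vertices.

We apply Lemma~\ref{simul} to the selected patches and compact the representation. The new union $G'$ has at
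most $(1-c')m$ vertices, for an absolute constant $c'>0$. We color $G'$ recursively, restore $G$, and extend
the coloring at each selected patch in constant time. If $k=3$, then $G$ is now colored. If $k=4$, then only
the holes are uncolored, and we finish by Lemma~\ref{extend}.

The recursion has depth $O(L)$, and the sizes of the graphs sum to $O(n)$. Apart from Lemma~\ref{extend}, one
level takes time $O(L\log^*n)$ and work $O(m)+L^{O(1)}$. The stated bounds follow. Using the second part of
Lemma~\ref{extend} gives time $O(\log^4n)$ and work $O(n\log^2n)$ for $k=4$.
\end{proof}

\section{Proof of correctness}\label{sec:correct}

It remains to prove Theorem~\ref{many}. From now on $G$ is an instance and $n=|V(G)|$ exceeds a suitable
constant. We say that $G$ is {\em rich} if it has $\Omega(n)$ patches of volume $O(1)$ with sound reductions.
The implied constants may depend on the parameters $\eta,\delta,\theta,\Delta$ below, all of which will
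receive absolute values. Thus our task is to show that $G$ is rich. We fix an outer face of $G$, so that every
cycle has an interior.

\begin{lemma}\label{euler}
If $X\subseteq V(G)$ is non-empty, then $G\setminus X$ has at most $2|X|$ components, and their vertex sets $Z$
satisfy $\sum_Z|N(Z)|\le6|X|$.
\end{lemma}

\begin{proof}
Let there be $q$ components; we may assume that $q\ge2$. Since $G$ is $3$-connected, each has at least three
neighbors. The bipartite graph of adjacencies between the components and $X$ is planar. Hence
$3q\le\sum_Z|N(Z)|\le2(q+|X|)$.
\end{proof}

Let $\mu=40\beta+21$, where $\beta$ is as in Lemma~\ref{bulky}. A {\em pocket} is a set $F$ of at least $\mu$
faces such that at most ten vertices are incident both with a face in $F$ and with a face not in $F$.

\begin{lemma}\label{pockets}
Let $\eta>0$ be fixed. If $G$ has at least $\eta n$ pairwise disjoint pockets, then $G$ is rich.
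\end{lemma}

\begin{proof}
There are at most $2n$ faces, so at least half of the pockets have at most $4/\eta$ faces. Let $F$ be one of
these, and let $X$ be the set of vertices incident with faces both in $F$ and outside $F$. Then
$1\le|X|\le10$. By Euler's formula the faces of $F$ are incident with at least $\mu/2$ vertices, and more than
$20\beta$ of them are not in $X$. All faces at such a vertex belong to $F$, so these vertices form a union of
components of $G\setminus X$. By Lemma~\ref{euler}, one of these components is a bulky patch. It has volume at
most $12/\eta$, and different pockets give different patches. Now use Lemma~\ref{bulky}.
\end{proof}

\begin{lemma}\label{laminar}
For every $\eta>0$ there is $\theta>0$ with the following property. If $G$ has a family of at least $\eta n$
pairwise non-crossing cycles of length at most five, then either $G$ is rich, or at least $\theta n$ of the
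cycles have pairwise disjoint interiors, each containing at most $2/\theta$ faces.
\end{lemma}

\begin{proof}
Let $\theta=\eta/(8\mu+8)$. Any two of the interiors are nested or disjoint, so they form a rooted forest under
inclusion. If this forest has at least $2\theta n$ leaves, then at least half of them contain at most $2/\theta$
faces, as required.

Otherwise the forest can be partitioned into at most $4\theta n$ descending paths in which every member except
the last has exactly one child. These paths contain at least $\eta n/(\mu+1)-4\theta n=4\theta n$ disjoint
segments of $\mu+1$ members. For each segment, the faces inside its first cycle and outside its last cycle form
a pocket. The smallest cycle of the family that encloses such a face belongs to the segment, so these pockets
are disjoint. Thus $G$ is rich by Lemma~\ref{pockets}.
\end{proof}

In both cases of the proof we eventually choose a large constant $\Delta$. A vertex is then {\em big} if its
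degree exceeds $\Delta$, and {\em small} otherwise. The set $B$ of big vertices satisfies $|B|\le6n/\Delta$. By
Lemma~\ref{euler}, at most $2|B|$ small vertices have no small neighbor.

\begin{proof}[Proof of Theorem~\ref{many} for $k=4$]
We first show that either $G$ is rich, or it has $\Omega(n)$ disjoint patches of volume $O(1)$, each of which is
D-reducible or has an exact cone reduction. By Theorem~\ref{inoue} and Lemma~\ref{laminar}, we may assume that
there are $\Omega(n)$ obstructing cycles with disjoint interiors, each containing $O(1)$ faces. Let $C$ be one of
them, and let $Z$ be the vertex set of a component of $G\setminus V(C)$ inside $C$. Then $U(Z)$ is a face of
$G[V(C)]$ inside $C$, so the ring of $Z$ is a cycle of length at most five. If this length is five, then the ring
is $C$, and $|Z|\ge2$ because $C$ is obstructing. In the second outcome of Lemma~\ref{birkhoff} the cone reduction
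is exact, since the new vertex leaves only three colors for the ring. This proves the assertion.

Let $Y$ be one of these patches, and suppose that it is D-reducible. If $|Y|\ge2$, then the cone reduction at $Y$
has hole $Y$. Suppose that $Y=\{v\}$ and that $v$ has a small neighbor $w$. Contracting $vw$ is a reduction at
$\{v,w\}$, and it has hole $Y$, because $w$ can take the color of the new vertex. If $\Delta$ is large enough, then
all these vertices $v$ are small, and the at most $12n/\Delta$ of them without a small neighbor account for less
than half of our patches. Hence $G$ is rich.
\end{proof}

For three colors we use two known results. The first is contained in~\cite[Algorithm~4.6]{DKT}.

\begin{theorem}\label{fourcycle}
If a cycle of length four bounds a face of a triangle-free plane graph, then each proper $3$-coloring of the cycle
extends to the graph.
\end{theorem}

The second is the planar case of the linear bound on critical graphs with a precolored subgraph
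in~\cite[Section~1.1]{Pos}, which builds on~\cite{PosTho}; see also~\cite{DKT3}. It is obtained by applying that
bound to a minimal subgraph $H'$ with the stated extension property.

\begin{theorem}\label{girth5}
There is a constant $\gamma\ge1$ with the following property. Let $H$ be a planar graph with no cycle of length at
most four, and let $X$ be an independent set in $H$. Then $H$ has a subgraph $H'$ with $X\subseteq V(H')$ and
$|V(H')|\le\gamma|X|$ such that every map $X\to\{1,2,3\}$ that extends to a proper $3$-coloring of $H'$ also extends
to one of $H$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{many} for $k=3$]
A path or cycle is {\em real} if all its edges are. We start with a way to remove a vertex.

\begin{itemize}
\item[(1)] {\em Let $Z$ be a patch with $|Z|\ge2$, and let $y\in Z$. If every coloring of $N(Z)$ that extends to
$Z\setminus\{y\}$ also extends to $Z$, then $Z$ has an exact reduction.}
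\end{itemize}

\noindent
Indeed, declare all edges at $y$ auxiliary, and contract an edge from $y$ to another vertex of $Z$. The effect on the
graph of real edges is the deletion of $y$. This proves (1).
\medskip

Let $\delta=1/(50\gamma)$.

\begin{itemize}
\item[(2)] {\em If at most $\delta n$ vertices lie on real $4$-cycles, then $G$ is rich.}
\end{itemize}

\noindent
Let $X$ consist of these vertices, the vertices of degree greater than $6/\delta$, and a set of at most $\delta n$
vertices whose deletion leaves components of bounded size. The last set exists by Theorem~\ref{separator}. Then
$|X|\le3\delta n$, and the components $Z$ of $G\setminus X$ have bounded volume. By Lemma~\ref{euler}, those with
$|Z|\le\gamma|N(Z)|$ contain at most $18\gamma\delta n$ vertices in total. The others contain at least $n/2$ vertices,
so there are $\Omega(n)$ of them.

Let $Z$ be one of the others. Let $H$ be the graph on $Z\cup N(Z)$ formed by the real edges with an end in $Z$. It has
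no cycle of length at most four. The subgraph given by Theorem~\ref{girth5} for $H$ and $N(Z)$ omits some $y\in Z$,
and so (1) applies. This proves (2).
\medskip

Let $\mathcal C$ be a maximal family of pairwise non-crossing real $4$-cycles.

\begin{itemize}
\item[(3)] {\em Every vertex of a real $4$-cycle lies on a member of $\mathcal C$.}
\end{itemize}

\noindent
Suppose that this fails for a vertex $z$, and let $x,y$ be its neighbors on a real $4$-cycle. The real paths of length
two from $x$ to $y$ divide the sphere into open disks. Let $C=xzyz'$ bound one of them. Since $C\notin\mathcal C$, some
$C'\in\mathcal C$ crosses $C$. Thus $C'$ contains a path through each side of $C$ with its ends on $C$. As there is no
real triangle, neither path is a single edge. Hence both have length two, and their common ends are opposite on $C$.
These ends are $x$ and $y$, because $z\notin V(C')$. This contradicts the choice of the disk, and proves (3).
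\medskip

By (2) and (3) we may assume that $|\mathcal C|\ge\delta n/4$. By Lemma~\ref{laminar} we may then assume that there are
at least $\theta n$ real $4$-cycles with disjoint interiors of bounded size, where $\theta$ is an absolute constant with
$0<\theta\le1$. Put $\Delta=1000(\mu+2)/\theta$, so that
\[
|B|\le\frac{\theta n}{100(\mu+2)} .
\]

Suppose that at least $\theta n/4$ of these cycles have a vertex inside. Let $C$ be such a cycle, and let $Z$ be the
vertex set of a component of $G\setminus V(C)$ inside $C$. Every coloring of $N(Z)$ extends greedily to $C$, and then to
$Z$ by Theorem~\ref{fourcycle}. If $|Z|\ge2$, then (1) applies to $Z$. If $Z=\{y\}$ and $y$ has a small neighbor $w$, then
(1) applies to $\{y,w\}$. At most $2|B|$ cycles fall under neither case, so $G$ is rich.

We may therefore assume that at least $3\theta n/4$ of the cycles enclose just two faces and an auxiliary diagonal. At
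most $3|B|$ edges have two big ends, so at most $6|B|$ of the cycles have such an edge as a side or as their diagonal. We
discard them and call the rest {\em quads}. There are at least $\theta n/2$ quads.

Each quad has two opposite vertices $u,v$ that are not joined by a real path of length three. For otherwise there would
be such a path for both opposite pairs; the two paths would run outside the quad and share an inner vertex, and this
would give a real triangle. We fix such a pair, with $\deg(u)\le\deg(v)$. To {\em fold} the quad, we first replace its
diagonal by an auxiliary edge $uv$, unless $u$ and $v$ are already adjacent, and then contract $uv$. In the graph of real
edges this identifies $u$ with $v$. It creates no real triangle, and every coloring of the result gives a coloring of $G$.

Call a quad {\em bad} if $v$ is big and, in addition, $u$ is big or has a big neighbor other than $v$.

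\begin{itemize}
\item[(4)] {\em Folding a quad that is not bad is an exact reduction at a patch of bounded volume that contains $u$.}
\end{itemize}

\noindent
Suppose that $v$ is small. If $u$ and $v$ are adjacent, then we take $Z=\{u,v\}$. Otherwise we take $Z=\{u,v,z\}$, where
$z$ is a small end of the diagonal. Now suppose that $v$ is big. Then we let $Z$ consist of $u$ and its neighbors other
than $v$, all of which are small, and we regard the contracted vertex as $v$. In each case the fold alters only $U(Z)$,
and every new edge has an end among the vertices that replace $Z$. This proves (4).
\medskip

A patch of bounded volume arises in (4) from boundedly many quads. So $G$ is rich unless at least $\theta n/4$ quads are
bad, and we assume the latter. We finish by finding many pockets.

To each vertex that plays the role of $u$ in some bad quad we assign a big vertex $x(u)$. If $u$ is big, then $x(u)=u$.
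If $u$ is small, then $x(u)$ is a big neighbor of $u$, chosen so that $x(u)\ne v$ for at least half of the bad quads in
which $u$ plays this role. This is possible: a unique big neighbor works for all of them, and of any two big neighbors
one works for at least half. We retain the bad quads with $x(u)\ne v$; there are at least $\theta n/8$.

In each retained quad draw an {\em arc} from $u$ to $v$, disregarding the diagonal. Let $J$ consist of $B$, the arcs and
their ends, and the edges $ux(u)$ for the small ends $u$. None of these edges is the diagonal of a retained quad. Indeed,
the two neighbors of $v$ on such a quad are small, so a diagonal with a big end must be $uv$, and $x(u)\ne v$. Thus $J$ is
a plane multigraph. Its edges $ux(u)$ form a forest of stars. Contracting them gives a loopless plane multigraph $J'$ with
vertex set $B$, whose edges are the arcs and whose faces correspond to those of $J$.

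Call two arcs {\em consecutive} if together they form the entire boundary of a face of $J'$, and divide the arcs into
maximal sequences of consecutive arcs. If we keep one arc from each sequence, then no face is a disk bounded by two
distinct edges. Hence there are at most $3|B|$ sequences, by Euler's formula. They therefore contain at least
\[
\frac{\theta n}{8(\mu+2)}-3|B|\ge\frac{\theta n}{20(\mu+2)}
\]
disjoint runs of $\mu+2$ consecutive arcs.

Consider the $\mu+1$ faces of $J$ between the arcs of one run. The closure of their union is bounded by a closed curve,
which consists of the first arc, the last arc, and at most two edges of one star. Let $F$ be the set of faces of $G$
contained in this region. It includes both faces of each of the $\mu$ middle quads. A vertex incident with faces both in
$F$ and outside $F$ belongs to the first or last quad, or is the center of the star; so there are at most nine such
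vertices. Thus $F$ is a pocket. Different runs use different faces of $J$, so their pockets are disjoint. By
Lemma~\ref{pockets}, $G$ is rich.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBE} P.~Aboulker, M.~Bonamy, N.~Bousquet and L.~Esperet,
Distributed coloring in sparse graphs with fewer colors,
{\em Electron.\ J.\ Combin.} {\bf26} (2019), P4.20.

\bibitem{AppHak} K.~Appel and W.~Haken,
Every planar map is four colorable,
{\em Contemp.\ Math.} {\bf98}, Amer.\ Math.\ Soc., 1989.

\bibitem{ACPS} S.~Arnborg, B.~Courcelle, A.~Proskurowski and D.~Seese,
An algebraic theory of graph reduction,
{\em J.\ ACM} {\bf40} (1993), 1134--1164.

\bibitem{Bat} K.~E.~Batcher,
Sorting networks and their applications,
{\em Proc.\ AFIPS Spring Joint Computer Conference} (1968), 307--314.

\bibitem{Bir} G.~D.~Birkhoff,
The reducibility of maps,
{\em Amer.\ J.\ Math.} {\bf35} (1913), 115--128.

\bibitem{Meta} H.~L.~Bodlaender, F.~V.~Fomin, D.~Lokshtanov, E.~Penninkx, S.~Saurabh and D.~M.~Thilikos,
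(Meta) kernelization,
{\em J.\ ACM} {\bf63} (2016), Article 44.

\bibitem{BodHag} H.~L.~Bodlaender and T.~Hagerup,
Parallel algorithms with optimal speedup for bounded treewidth,
{\em SIAM J.\ Comput.} {\bf27} (1998), 1725--1746.

\bibitem{BoyKar} J.~Boyar and H.~Karloff,
Coloring planar graphs in parallel,
{\em J.\ Algorithms} {\bf8} (1987), 470--479.

\bibitem{CheMuk} S.~Chechik and D.~Mukhtar,
Optimal distributed coloring algorithms for planar graphs in the LOCAL model,
{\em Proc.\ SODA} (2019); arXiv:1804.00137.

\bibitem{ChrEpp} M.~Chrobak and D.~Eppstein,
Planar orientations with low out-degree and compaction of adjacency matrices,
{\em Theoret.\ Comput.\ Sci.} {\bf86} (1991), 243--266.

\bibitem{CHW} A.~Czygrinow, M.~Ha\'n\'ckowiak and W.~Wawrzyniak,
Fast distributed approximations in planar graphs,
{\em Proc.\ DISC} (2008), 78--92.

\bibitem{DKT} Z.~Dvo\v{r}\'ak, K.~Kawarabayashi and R.~Thomas,
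Three-coloring triangle-free planar graphs in linear time,
{\em ACM Trans.\ Algorithms} {\bf7} (2011), Article 41; arXiv:1302.5121.

\bibitem{DKT3} Z.~Dvo\v{r}\'ak, D.~Kr\'al' and R.~Thomas,
Three-coloring triangle-free graphs on surfaces III. Graphs of girth five,
{\em J.\ Combin.\ Theory Ser.\ B} {\bf145} (2020), 376--432.

\bibitem{GhaJia} M.~Ghaffari and C.~Jiang,
True work-efficiency in parallel derandomization, arXiv:2608.21987.

\bibitem{GPS} A.~V.~Goldberg, S.~A.~Plotkin and G.~E.~Shannon,
Parallel symmetry-breaking in sparse graphs,
{\em SIAM J.\ Discrete Math.} {\bf1} (1988), 434--446.

\bibitem{Gro} H.~Gr\"otzsch,
Ein Dreifarbensatz f\"ur dreikreisfreie Netze auf der Kugel,
{\em Wiss.\ Z.\ Martin-Luther-Univ.\ Halle-Wittenberg Math.-Natur.\ Reihe} {\bf8} (1959), 109--120.

\bibitem{HCD} T.~Hagerup, M.~Chrobak and K.~Diks,
Optimal parallel 5-colouring of planar graphs,
{\em SIAM J.\ Comput.} {\bf18} (1989), 288--300.

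\bibitem{He} X.~He,
Efficient parallel and sequential algorithms for 4-coloring perfect planar graphs,
{\em Algorithmica} {\bf5} (1990), 545--559.

\bibitem{HutMel} C.~Hutton and A.~Melrod,
Truly work-efficient parallel deterministic $(\Delta+1)$-coloring and maximal independent set,
arXiv:2608.08296.

\bibitem{Near} Y.~Inoue, K.~Kawarabayashi, A.~Miyashita, B.~Mohar, C.~Thomassen and M.~Thorup,
The Four Color Theorem with linearly many reducible configurations and near-linear time coloring,
{\em Proc.\ FOCS} (2026); arXiv:2603.24880.

\bibitem{Lin} Y.~Inoue, K.~Kawarabayashi, A.~Miyashita, B.~Mohar, C.~Thomassen and M.~Thorup,
Four-coloring planar graphs in linear time, arXiv:2610.39753.

\bibitem{JaJa} J.~J\'aJ\'a,
An Introduction to Parallel Algorithms, Addison-Wesley, 1992.

\bibitem{Khu} S.~Khuller,
Coloring algorithms for $K_5$-minor free graphs,
{\em Inform.\ Process.\ Lett.} {\bf34} (1990), 203--208.

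\bibitem{Kow} \L.~Kowalik,
Fast 3-coloring triangle-free planar graphs,
{\em Algorithmica} {\bf58} (2010), 770--789.

\bibitem{LevRon} R.~Levi and D.~Ron,
A quasi-polynomial time partition oracle for graphs with an excluded minor,
{\em ACM Trans.\ Algorithms} {\bf11} (2015), Article 24.

\bibitem{LipTar} R.~J.~Lipton and R.~E.~Tarjan,
Applications of a planar separator theorem,
{\em SIAM J.\ Comput.} {\bf9} (1980), 615--627.

\bibitem{Luby} M.~Luby,
Removing randomness in parallel computation without a processor penalty,
{\em J.\ Comput.\ System Sci.} {\bf47} (1993), 250--286.

\bibitem{Naor} J.~Naor,
A fast parallel coloring of planar graphs with five colors,
{\em Inform.\ Process.\ Lett.} {\bf25} (1987), 51--53.

\bibitem{Pos} L.~Postle,
3-list-coloring graphs of girth at least five on surfaces,
{\em J.\ Combin.\ Theory Ser.\ B} {\bf147} (2021), 1--36; arXiv:1710.06898.

\bibitem{PosTho} L.~Postle and R.~Thomas,
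Hyperbolic families and coloring graphs on surfaces,
{\em Trans.\ Amer.\ Math.\ Soc.\ Ser.\ B} {\bf5} (2018), 167--221.

\bibitem{RamRei} V.~Ramachandran and J.~Reif,
Planarity testing in parallel,
{\em J.\ Comput.\ System Sci.} {\bf49} (1994), 517--561.

\bibitem{RSST} N.~Robertson, D.~P.~Sanders, P.~D.~Seymour and R.~Thomas,
The four-colour theorem,
{\em J.\ Combin.\ Theory Ser.\ B} {\bf70} (1997), 2--44.

\bibitem{ShiVis} Y.~Shiloach and U.~Vishkin,
An $O(\log n)$ parallel connectivity algorithm,
{\em J.\ Algorithms} {\bf3} (1982), 57--67.

\bibitem{Tur} G.~Tur\'an,
On the succinct representation of graphs,
{\em Discrete Appl.\ Math.} {\bf8} (1984), 289--294.

\end{thebibliography}
\end{document}
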